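\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[left=2.9cm,right=2.9cm,top=2.8cm,bottom=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Rot}{\mathcal R}
\newcommand{\F}{\mathcal F}

\title[Hopf solitons for the Landau--Lifshitz equation]{Existence of Hopf solitons of every degree for the Landau--Lifshitz equation with easy-axis anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation
\[
u\times\bigl(\Delta u+(u_3-\nu)e_3\bigr)=c\,\partial_3u,\qquad u:\R^3\to\mathbb S^2,
\]
which describes solitary waves of frequency $\nu$ and speed $c$ in an easy-axis ferromagnet. For every $\nu\in(0,1)$, every integer $k$ and every sufficiently small $c\neq0$, we obtain a smooth, exponentially localized solution with Hopf invariant $k$. For $c=0$, we show that such solutions with nonzero Hopf invariant exist if and only if $0<\nu<1$. Solitons of this kind were predicted by Dzyaloshinskii and Ivanov in 1979 and, to our knowledge, had only been found numerically. The proof rests on a nonlocal perturbation of the equation, which is removed by a Pohozaev identity. Along the way, the planar precessing soliton of degree one is shown to be unique and nondegenerate at every frequency.
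\end{abstract}

\maketitle

\section{Introduction and main results}

This paper deals with topologically nontrivial solutions of
\begin{equation}\label{eq}
u\times\bigl(\Delta u+(u_3-\nu)e_3\bigr)=c\,\partial_3u,\qquad u:\R^3\to\mathbb S^2,
\end{equation}
where $\nu,c\in\R$ and $e_3=(0,0,1)$. Problem \eqref{eq} comes from the Landau--Lifshitz equation
\begin{equation}\label{LL}
\partial_tm+m\times(\Delta m+m_3e_3)=0,
\end{equation}
which governs the magnetization of a ferromagnet with easy axis $e_3$. If $\Rot_\alpha$ denotes the rotation of angle $\alpha$ about $e_3$, then $m(t,x)=\Rot_{\nu t}u(x-cte_3)$ solves \eqref{LL} exactly when $u$ solves \eqref{eq}. For the physical background we refer to \cite{KIK,RV}.

We call a solution of \eqref{eq} \emph{localized} if it is smooth and $|u-e_3|+|\nabla u|$ decays exponentially. Such a solution extends to a continuous map $\mathbb S^3\to\mathbb S^2$. Its homotopy class is given by the Hopf invariant $\mathcal H(u)\in\mathbb Z$, the linking number of the preimages of two regular values. A localized solution with $\mathcal H(u)\ne0$ is called a \emph{Hopf soliton}.

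A scaling argument shows that \eqref{LL} has no static Hopf solitons. In \cite{DI}, Dzyaloshinskii and Ivanov argued that precession can prevent the collapse, and predicted Hopf solitons with $\nu\neq0$. Papanicolaou \cite{P} suggested that they travel like vortex rings. Cooper \cite{C} computed travelling rings in the isotropic model, and Sutcliffe \cite{S} simulated their evolution. For \eqref{eq}, Borisov and Rybakov found numerically both standing \cite{BR1} and travelling \cite{BR2} Hopf solitons.

The rigorous results concern other situations. In the plane, Gustafson and Shatah \cite{GS} obtained precessing solutions of \eqref{LL} with nonzero degree and proved their stability under equivariant perturbations. For the easy-plane equation, in which the term $m_3e_3$ has the opposite sign, Lin and Wei \cite{LW} constructed smooth travelling waves of small speed in all dimensions $N\ge2$. Their three-dimensional waves factor through a half-plane and are therefore homotopically trivial. Recently, Juneman, Li and Wei \cite{JLW} obtained easy-plane waves at every subsonic speed. These are smooth for $N=2$ and are solutions in the sense of distributions for $N\ge3$. Energy minimizers with prescribed Hopf invariant were found by Lin and Yang \cite{LY} in the Faddeev model, whose energy contains a stabilizing quartic term that is absent here.

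This leaves the question of whether \eqref{eq} has any Hopf soliton, and which Hopf invariants and frequencies can occur. Our first result shows that every integer occurs.

\begin{Theorem}\label{T1}
Let $0<\nu<1$ and $k\in\mathbb Z$. There is $c_0>0$ such that, for every $c$ with $0<|c|<c_0$, problem \eqref{eq} has a nonconstant localized solution $u$ with $\mathcal H(u)=k$.
\end{Theorem}

The solution is a ring of radius comparable to $1/|c|$. Its cross-section is a planar soliton, twisted $k$ times along the ring. Three difficulties have to be overcome.

First, a map with any Hopf invariant can be shrunk until its energy is arbitrarily small, so energy bounds do not preserve the homotopy class. We therefore work near an explicit ring of radius $R$. There the linearized operator is almost singular, because $R$ can be varied. To handle this we use a perturbation that resembles the approach of Zhang, Liu, Tang and Zhang \cite{ZLTZ} for quasilinear Schr\"odinger equations, see also \cite{LLZ}. They insert a term whose coefficient depends on the $L^2$ mass of the unknown, solve the resulting nonlocal problem, and return to the original equation by a Pohozaev identity. In our setting the mass density is $\frac12|u-e_3|^2=1-u_3$, and we replace the speed $c$ by a moment of this density. In \cite{ZLTZ} the nonlocal term bounds Palais--Smale sequences. Here it makes the linearized operator uniformly invertible, so that a fixed point argument of the type used in \cite{AMN,LW} applies. A Pohozaev identity then determines the nonlocal coefficient accurately enough for us to give it the prescribed value.

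Second, we need the nondegeneracy of the planar soliton at every frequency, where no small parameter is available. For radial perturbations we use a Wronskian argument in the spirit of Kwong \cite{K} and McLeod \cite{M}. For the others we use a Fourier decomposition, as was done for Ginzburg--Landau vortices in \cite{Mi} and for chiral skyrmions in \cite{LM}. Both arguments depend on a sign and convexity property of the soliton, proved in Lemma \ref{shape}.

Third, the twist produces the singular coefficient $k^2/(x_1^2+x_2^2)$, and the constraint $|u|=1$ is nonlinear. We deal with both points by solving in $\R^3$ an unconstrained system whose solutions are automatically sphere-valued. The resulting estimates remain uniform when $k$ is as large as a multiple of $R$.

For such large twists the ring can be at rest. This leads to our second result, which gives the exact range of frequencies of standing Hopf solitons.

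\begin{Theorem}\label{T2}
Let $c=0$. If $0<\nu<1$, there is $k_0$ such that, for every integer $k$ with $|k|\ge k_0$, problem \eqref{eq} has a localized solution $u$ with $\mathcal H(u)=k$. If $\nu\notin(0,1)$, the only localized solution is $u\equiv e_3$.
\end{Theorem}

\begin{Remark}
The constants $c_0$ and $k_0$ are not explicit. We make no claim about stability, about standing solitons with small $|k|$, or about the isotropic model.
\end{Remark}

Finally we state the planar result. Write points of $\R^2$ as $(s,z)=\rho(\cos\chi,\sin\chi)$, and let $0<\mu<1$. The map
\begin{equation}\label{Q}
Q=\bigl(\sin\phi(\rho)\cos\chi,\ \sin\phi(\rho)\sin\chi,\ \cos\phi(\rho)\bigr)
\end{equation}
solves $Q\times(\Delta Q+(Q_3-\mu)e_3)=0$ when
\begin{equation}\label{ode}
\phi''+\frac{\phi'}{\rho}=\Bigl(1+\frac1{\rho^2}\Bigr)\sin\phi\cos\phi-\mu\sin\phi .
\end{equation}
A \emph{profile} is a solution of \eqref{ode} such that $\phi'<0$ on $(0,\infty)$, $\phi(\infty)=0$, and $\phi=\pi-b\rho+O(\rho^3)$ near $0$ for some $b>0$. The \emph{Jacobi operator} $\mathcal J$ is the linearization at $Q$ of
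\[
v\mapsto-\bigl[\Delta v+(v_3-\mu)e_3\bigr]^\top,
\]
where $v$ is sphere-valued and $\top$ denotes the component orthogonal to $v$. It is a symmetric operator on vector fields orthogonal to $Q$.

\begin{Theorem}\label{T3}
For every $\mu\in(0,1)$ there is exactly one profile $\phi_\mu$. The corresponding map $Q_\mu$ is smooth and depends continuously on $\mu$ in $C^2_{loc}(\R^2)$. Every bounded solution $w\perp Q_\mu$ of $\mathcal Jw=0$ is a linear combination of $\partial_sQ_\mu$, $\partial_zQ_\mu$ and $e_3\times Q_\mu$.
\end{Theorem}

Section 2 contains the Pohozaev identity and the basic properties of profiles. Theorems \ref{T1} and \ref{T2} are proved in Sections 3 and 4. Both use Theorem \ref{T3}, whose proof in Section 5 depends only on Section 2.

\section{Preliminaries}

We use cylindrical coordinates $x=(r\cos\vartheta,r\sin\vartheta,z)$ in $\R^3$, and we set
\[
V(u)=\tfrac12(1-u_3^2)-\nu(1-u_3),\qquad \Pi u=(u_1,u_2,0),\qquad Su=(u_1,-u_2,u_3).
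\]
The letter $C$ stands for positive constants which may change from line to line.

\begin{lemma}\label{poh}
Every localized solution of \eqref{eq} satisfies
\begin{equation}\label{P}
\int_{\R^3}\bigl(|u_z|^2+2V(u)\bigr)=c\int_{\R^3}r\,u\cdot(u_r\times u_z).
\end{equation}
\end{lemma}

\begin{proof}
Taking the cross product of \eqref{eq} with $u$, we see that $-\Delta u-(u_3-\nu)e_3-c\,u\times u_z$ is parallel to $u$. Multiply it by $ru_r=x_1\partial_1u+x_2\partial_2u$, which is orthogonal to $u$, and integrate by parts. The first term gives $-\int|u_z|^2$ and the second gives $\int r\partial_rV(u)=-2\int V(u)$. The third gives the right-hand side of \eqref{P}.
\end{proof}

For a solution of \eqref{ode}, put $h=\cos\phi$ and $P=\frac12(\rho^2\phi'^2-\sin^2\phi)$. Then
\begin{equation}\label{Pprime}
P'=\rho^2(\mu-h)h'.
\end{equation}
In the rest of this section $\phi$ is any profile, so that $h$ increases from $-1$ to $1$. At infinity, $\phi$ is a positive decaying solution of $\phi''+\phi'/\rho=(1-\mu+o(1))\phi$. By the usual comparison argument, $-\phi'/\phi\to\sqrt{1-\mu}$, and $\phi,\phi',\phi''$ decay exponentially. Define
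\[
y=-\frac{\rho\phi'}{\sin\phi},\qquad G=\frac{y-y^{-1}}{\rho^2},\qquad q=1-Gy,
\]
and
\[
g=\phi'^2-\Bigl(1+\frac1{\rho^2}\Bigr)\sin^2\phi=-q\sin^2\phi .
\]
Let a dot denote the derivative with respect to $t=\log\rho$. Equation \eqref{ode} gives
\begin{equation}\label{sys}
\dot h=y(1-h^2),\qquad \dot y=\rho^2(\mu-qh),\qquad \frac{dg}{dh}=2(\mu-G).
\end{equation}

The next lemma is the main tool for both the nondegeneracy and the standing solitons.

\begin{lemma}\label{shape}
For every profile the following hold.
\begin{enumerate}
\item $1<y<\sqrt{1+\rho^2}$. In particular $G>0$, $0<q<1$ and $g<0$.
\item $\dot y>0$.
\item $\dot G\le0$. As a function of $h\in[-1,1]$, $g$ is convex and vanishes at $h=\pm1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $P$ vanishes at $0$ and at $\infty$. By \eqref{Pprime} it first increases and then decreases strictly. Hence $P>0$, that is, $y>1$.

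Near $\rho=0$, \eqref{Pprime} gives $P\sim\frac14(1+\mu)b^2\rho^4$, so $q\to\frac12(1-\mu)$. At infinity $q\to\mu$. Thus $f=y^2-1-\rho^2=-\rho^2q$ is negative near both ends. By \eqref{sys},
\[
\dot f=2yhf+2\rho^2(\mu y-1).
\]
Suppose that $f$ has a zero. At the first zero $\dot f\ge0$, so $\mu\sqrt{1+\rho^2}\ge1$. At the last zero $\dot f\le0$, so $\mu\sqrt{1+\rho^2}\le1$. Hence there is a single zero, and it is a maximum point of $f$ at which $\mu y=1$. At this point $\ddot f=2\rho^2\mu\dot y=2\mu^2\rho^4>0$, a contradiction.

(2) By (1), $g=-q(1-h^2)$ vanishes at $h=\pm1$. Therefore
\[
q(1-h^2)=\int_h^12(\mu-G)\,dh<2\mu(1-h).
\]
For $h>0$ this gives $qh<2\mu h/(1+h)<\mu$. For $h\le0$ the inequality $qh<\mu$ is obvious. So $\dot y>0$.

(3) Let
\begin{equation}\label{Gam}
\Gamma=\dot G=(1+y^{-2})(\mu-qh)-2G .
\end{equation}
Since $\dot q=-\Gamma y-G\dot y$, we have
\begin{equation}\label{Gamdot}
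\dot\Gamma=\bigl[(y+y^{-1})h-2\bigr]\Gamma-2y^{-3}\dot y(\mu-qh)+(1+y^{-2})(G\dot yh-q\dot h).
\end{equation}
By (1) and (2), $\dot\Gamma<0$ wherever $h\le0$ and $\Gamma\ge0$. If $\Gamma(t_0)\ge0$ and $h(t_0)\le0$, then $\Gamma$ is positive and decreasing on $(-\infty,t_0)$, so $G\to-\infty$ as $t\to-\infty$. This is impossible. Hence $\Gamma<0$ wherever $h\le0$.

Suppose now that $\Gamma>0$ on a maximal interval $(t_1,t_2)$. Then $t_1$ is finite and $h(t_1)>0$. Also $t_2$ is finite, since $G>0$ and $G\to0$ at infinity. At a zero of $\Gamma$ we have
\[
\mu-qh=\frac{2Gy^2}{1+y^2},\qquad \dot y=\frac{2y(y^2-1)}{1+y^2},
\]
and \eqref{Gamdot} becomes $\dot\Gamma=(y+y^{-1})\,\Xi$, where
\[
\Xi=2G\,\frac{y^2-1}{y^2+1}\Bigl[h-\frac{4y}{(1+y^2)^2}\Bigr]-q(1-h^2).
\]
Thus $\Xi(t_1)\ge0\ge\Xi(t_2)$. In particular the square bracket is positive at $t_1$. On $[t_1,t_2]$ the functions $G$, $y$ and $h$ increase, and $4y/(1+y^2)^2$ decreases because $y>1$. So the first term of $\Xi$ increases. The positive functions $q=1-Gy$ and $1-h^2$ decrease strictly. It follows that $\Xi(t_2)>\Xi(t_1)$, a contradiction.

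Hence $\dot G\le0$, and $g$ is convex by \eqref{sys}.
\end{proof}

Set
\[
D=\frac12\int_{\R^2}|\nabla Q|^2=\int_{\R^2}|Q_z|^2,\qquad \Sigma=\int_{\R^2}\sin^2\phi .
\]

\begin{lemma}\label{ints}
For every profile,
\[
\int_{\R^2}Q\cdot(Q_s\times Q_z)=-4\pi,\qquad \Sigma=2\mu\int_{\R^2}(1-h),\qquad D\le\frac12\Sigma+4\pi .
\]
Moreover, $\Sigma\to\infty$ as $\mu\to0$.
\end{lemma}

\begin{proof}
The first identity follows from $Q\cdot(Q_s\times Q_z)=-h'/\rho$. For the second, observe that $(\mu-h)h'$ is the derivative of $\frac12(1-h^2)-\mu(1-h)$, and integrate \eqref{Pprime} by parts over $(0,\infty)$. Since $g<0$ and $y>1$,
\[
D=\frac12\int_{\R^2}\Bigl(\phi'^2+\frac{\sin^2\phi}{\rho^2}\Bigr)
\le\frac12\Sigma+\int_{\R^2}\frac{\sin^2\phi}{\rho^2}
=\frac12\Sigma+2\pi\int_{-1}^1\frac{dh}{y}\le\frac12\Sigma+4\pi .
\]

Let $\rho_*$ be the point where $h=-\frac12$. By \eqref{sys} and Lemma \ref{shape}, $\int_{-1}^1G\,dh=2\mu$, so $G(\rho_*)\le4\mu$. From \eqref{Gam} and $\Gamma\le0$ we then get $q(\rho_*)\le16\mu$. For $\mu<1/16$ this yields
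\[
\sqrt{1+\rho_*^2}>y(\rho_*)=\frac{1-q(\rho_*)}{G(\rho_*)}\ge\frac{1-16\mu}{4\mu}.
\]
So $\rho_*\to\infty$ as $\mu\to0$, and
\[
\Sigma=2\pi\int_{-1}^1\frac{\rho^2}{y}\,dh\ge\frac{3\pi\rho_*^2}{\sqrt{1+\rho_*^2}}\to\infty. \qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{T1}}

In this section we fix $\nu\in(0,1)$ and $K\ge1$, and consider an integer $k\ge0$ and a large radius $R$ with $k\le KR$. All constants depend only on $\nu$ and $K$.

\subsection{A perturbed problem}

Put
\[
\kappa=\frac kR,\qquad a=1+\kappa^2,\qquad \beta=\frac12\sqrt{1-\nu},\qquad \gamma=\frac34\sqrt{1-\nu}.
\]
Let $\Phi(\rho)=\phi_{\nu/a}(\sqrt a\,\rho)$, and let $Q^\kappa$ be the map \eqref{Q} with angle $\Phi$. Then
\begin{equation}\label{Qk}
Q^\kappa\times\bigl(\Delta Q^\kappa+(aQ^\kappa_3-\nu)e_3\bigr)=0 .
\end{equation}
Where $\Phi$ is small, we have $\Phi''+\Phi'/\rho\ge\gamma^2\Phi$. By the continuity in Theorem \ref{T3} and the maximum principle, $Q^\kappa-e_3$ and its derivatives of order at most two are bounded by $Ce^{-\gamma\rho}$, uniformly for $\kappa\in[0,K]$.

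In $\R^3$ we write $s=r-R$. Then $\rho=(s^2+z^2)^{1/2}$ is the distance to the circle $\{r=R,\ z=0\}$. Fix a smooth function $\eta$ with $0\le\eta\le1$, $\eta=1$ on $[0,\frac14]$ and $\eta=0$ on $[\frac12,\infty)$. Let $\widetilde Q$ be the map \eqref{Q} with angle $\eta(\rho/R)\Phi(\rho)$. Our approximate solution is
\[
U(x)=\Rot_{k\vartheta}\,\widetilde Q(r-R,z).
\]
It is smooth and equals $e_3$ outside the tube $\{\rho\le R/2\}$. In the tube we have $k/r\le2K$, so
\begin{equation}\label{Udecay}
|U-e_3|+|\nabla U|\le Ce^{-\gamma\rho}.
\end{equation}

For large $R$, both $-e_3$ and $(1,0,0)$ are regular values of $U$. The preimage of the first is the circle $\{\rho=0\}$. The preimage of the second is the closed curve $\{\Phi(\rho)=\pi/2,\ \chi=-k\vartheta\}$, which winds $k$ times around that circle. Therefore
\begin{equation}\label{hopf}
|\mathcal H(U)|=k .
\end{equation}

For maps $u:\R^3\to\R^3\setminus\{0\}$, define
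\[
\F(u)=-\Delta u-(u_3-\nu)e_3-\frac{|\nabla u|^2-(u_3-\nu)u_3-\frac12(|u|^2-1)}{|u|^2}\,u .
\]
A direct computation gives
\begin{equation}\label{normal}
u\cdot\F(u)=\tfrac12(1-\Delta)\bigl(|u|^2-1\bigr).
\end{equation}
If $|u|=1$, then $\F(u)=-[\Delta u+(u_3-\nu)e_3]^\top$, and \eqref{eq} is equivalent to $\F(u)=c\,u\times u_z$. The perturbed problem is
\begin{equation}\label{pert}
\F(u)=\ell(u)\,u\times u_z,\qquad \ell(u)=\int_{\R^3}\frac{r-R}{2\pi r}\,(1-u_3)\,dx .
\end{equation}

We look for a solution $u=U+\xi$. For $j=0,1$, let $X^j$ be the space of maps $\xi\in C^j(\R^3,\R^3)$ such that
\begin{equation}\label{sym}
\xi(\Rot_\alpha x)=\Rot_{k\alpha}\xi(x)\ \ \text{for all }\alpha,\qquad \xi(x_1,-x_2,-x_3)=S\xi(x),
\end{equation}
and whose norm
\[
\|\xi\|_0=\sup e^{\beta\rho}|\xi|,\qquad\text{respectively}\qquad \|\xi\|_1=\sup e^{\beta\rho}(|\xi|+|\nabla\xi|),
\]
is finite. The map $U$ has the symmetries \eqref{sym}, and they are preserved by $\F$ and by $u\mapsto u\times u_z$. Since $U_3$ is even in $s$, we have $\ell(U)=0$. Hence
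\[
\ell(U+\xi)=\ell_0(\xi):=-\iint_{s>-R}s\,\xi_3\,ds\,dz,\qquad |\ell_0(\xi)|\le C\|\xi\|_0 .
\]
Problem \eqref{pert} now reads
\begin{equation}\label{fix}
\mathcal L\xi=-\F(U)-\mathcal N(\xi),
\end{equation}
where
\begin{align*}
\mathcal L\xi&=\F'(U)\xi-\ell_0(\xi)\,U\times U_z,\\
\mathcal N(\xi)&=\F(U+\xi)-\F(U)-\F'(U)\xi-\ell_0(\xi)\bigl[(U+\xi)\times(U+\xi)_z-U\times U_z\bigr].
\end{align*}

\begin{lemma}\label{err}
We have $\|\F(U)\|_0\le C/R$. If $\|\xi\|_1,\|\tilde\xi\|_1\le\frac12$, then
\[
\|\mathcal N(\xi)-\mathcal N(\tilde\xi)\|_0\le C\bigl(\|\xi\|_1+\|\tilde\xi\|_1\bigr)\|\xi-\tilde\xi\|_1 .
\]
\end{lemma}

\begin{proof}
For $u=\Rot_{k\vartheta}v(s,z)$ one has
\begin{equation}\label{red}
\Delta u=\Rot_{k\vartheta}\Bigl(\Delta v+\frac1rv_s-\frac{k^2}{r^2}\Pi v\Bigr),\qquad
|\nabla u|^2=|\nabla v|^2+\frac{k^2}{r^2}|\Pi v|^2 .
\end{equation}
Thus $\F(U)$ vanishes outside the tube, while in the tube
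\[
|\F(U)|\le\bigl|\widetilde Q\times\bigl(\Delta\widetilde Q+(a\widetilde Q_3-\nu)e_3\bigr)\bigr|+\frac1r|\widetilde Q_s|+\Bigl|\frac{k^2}{r^2}-\kappa^2\Bigr|\,|\Pi\widetilde Q| .
\]
By \eqref{Qk}, the first term vanishes for $\rho\le R/4$. Also $|k^2/r^2-\kappa^2|\le C\rho/R$ in the tube. So $|\F(U)|\le CR^{-1}(1+\rho)e^{-\gamma\rho}$, which gives the first estimate.

The second estimate follows from Taylor's formula and the bound on $\ell_0$, because $\F(u)+\Delta u$ is a smooth function of $(u,\nabla u)$ for $|u|\ge\frac12$.
\end{proof}

\subsection{The linearized operator}

\begin{lemma}\label{inv}
There is $R_0$ such that, if $R\ge R_0$ and $f\in X^0$, the equation $\mathcal L\xi=f$ has a unique distributional solution $\xi\in X^1$. It satisfies $\|\xi\|_1\le C\|f\|_0$.
\end{lemma}

\begin{proof}
One computes $\F'(e_3)=-\Delta+M$, where $M=\operatorname{diag}(1-\nu,1-\nu,1)$. Hence $\mathcal L=-\Delta+M+B$, where $B\xi$ is supported in the tube and, by \eqref{Udecay},
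\begin{equation}\label{B}
|B\xi|\le Ce^{-\gamma\rho}\bigl(|\xi|+|\nabla\xi|+|\ell_0(\xi)|\bigr).
\end{equation}
The operator $(-\Delta+M)^{-1}$ acts on each component by convolution with $e^{-m|x|}/(4\pi|x|)$, where $m\ge\sqrt{1-\nu}$. Since $\rho$ is $1$-Lipschitz,
\begin{equation}\label{green}
\|(-\Delta+M)^{-1}f\|_1\le C\|f\|_0 .
\end{equation}
The same bound holds with $\gamma$ in place of $\beta$. Together with local $W^{2,p}$ estimates, this shows that $(-\Delta+M)^{-1}B$ is compact on $X^1$. By the Fredholm alternative, it is enough to prove the estimate $\|\xi\|_1\le C\|\mathcal L\xi\|_0$.

Suppose that it fails. Then there are $R_n\to\infty$, $k_n$ and $\xi_n$ such that $k_n/R_n\to\kappa\in[0,K]$, $\|\xi_n\|_1=1$ and $\|\mathcal L\xi_n\|_0\to0$. Write $\xi_n=\Rot_{k_n\vartheta}w_n(s,z)$. By \eqref{red} and local $W^{2,p}$ estimates, a subsequence of $w_n$ converges in $C^1_{loc}(\R^2)$ to a map $w$ with
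\[
|w|+|\nabla w|\le e^{-\beta\rho},\qquad w(s,-z)=Sw(s,z).
\]
By dominated convergence, $\ell_0(\xi_n)\to\ell_\infty(w):=-\int_{\R^2}s\,w_3$.

Let $\F_\kappa$ be the planar operator obtained from $\F$ by replacing $\Delta u$ with $\Delta v-\kappa^2\Pi v$, and $|\nabla u|^2$ with $|\nabla v|^2+\kappa^2|\Pi v|^2$. With $Q=Q^\kappa$, the limit equation is
\begin{equation}\label{lim}
\F_\kappa'(Q)w=\ell_\infty(w)\,Q\times Q_z .
\end{equation}
For sphere-valued $v$ we have $\F_\kappa(v)=-[\Delta v+(av_3-\nu)e_3]^\top$, so $\F_\kappa(Q)=0$. Identity \eqref{normal} also holds for $\F_\kappa$. Linearizing it at $Q$ and using \eqref{lim}, we find $(1-\Delta)(Q\cdot w)=0$. Hence $w\perp Q$.

On fields orthogonal to $Q$, the operator $\F_\kappa'(Q)$ is the Jacobi operator of $Q_{\nu/a}$, up to a dilation and the factor $a$. It is symmetric and annihilates $Q_s$. Multiplying \eqref{lim} by $Q_s$ and using Lemma \ref{ints}, we obtain
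\[
0=\ell_\infty(w)\int_{\R^2}(Q\times Q_z)\cdot Q_s=4\pi\,\ell_\infty(w).
\]
By Theorem \ref{T3}, $w$ is therefore a combination of $Q_s$, $Q_z$ and $e_3\times Q$. The map $w\mapsto Sw(s,-z)$ fixes the first of these fields and reverses the sign of the other two. So $w$ is a multiple of $Q_s$. Since
\[
\ell_\infty(Q_s)=-\int_{\R^2}(1-Q_3)\neq0,
\]
we conclude that $w=0$.

It follows that $\ell_0(\xi_n)\to0$, and that $|\xi_n|+|\nabla\xi_n|\to0$ uniformly where $\rho$ is bounded. Since $\gamma>\beta$, \eqref{B} gives $\|B\xi_n\|_0\to0$. Then $\|\xi_n\|_1\to0$ by \eqref{green}, a contradiction.
\end{proof}

\subsection{Solutions of the perturbed problem}

\begin{lemma}\label{sol}
There is $R_1$ such that, for $R\ge R_1$ and $0\le k\le KR$, problem \eqref{pert} has a solution $u_{k,R}=U+\xi$ with $\|\xi\|_1\le C/R$. It is a localized solution of \eqref{eq} with speed
\[
c_k(R):=\ell(u_{k,R}),
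\]
and $|\mathcal H(u_{k,R})|=k$. For fixed $k$, the function $c_k$ is continuous.
\end{lemma}

\begin{proof}
By Lemmas \ref{err} and \ref{inv}, there is $\delta\in(0,\frac12)$ such that, for large $R$, the map
\[
\xi\mapsto-\mathcal L^{-1}\bigl(\F(U)+\mathcal N(\xi)\bigr)
\]
is a contraction of the ball $\{\|\xi\|_1\le\delta\}$ with constant $\frac12$. Its fixed point is the only solution of \eqref{fix} in this ball, and it satisfies $\|\xi\|_1\le C/R$.

The map $u=U+\xi$ is smooth by elliptic regularity. By \eqref{normal} and \eqref{pert}, the bounded function $|u|^2-1$ is annihilated by $1-\Delta$, so $|u|=1$. Thus $u$ is a localized solution of \eqref{eq} with $c=\ell(u)$. The homotopy $(U+\tau\xi)/|U+\tau\xi|$, $0\le\tau\le1$, together with \eqref{hopf} gives $|\mathcal H(u)|=k$.

Finally, let $R_n\to R$ with $k$ fixed, and let $\xi_n$ be the corresponding fixed points. By Theorem \ref{T3}, the approximate solutions converge in $C^2$. By local $W^{2,p}$ estimates, every subsequence of $\xi_n$ has a further subsequence converging in $C^1_{loc}$. The nonlocal coefficient passes to the limit by dominated convergence. The limit solves \eqref{fix} for the radius $R$ and lies in the ball, so it equals $\xi$. Hence $c_k(R_n)\to c_k(R)$.
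\end{proof}

\subsection{Return to the original problem}

So far we only know that $|c_k(R)|\le C/R$. The Pohozaev identity gives the leading term. Write $D(\mu)$ and $\Sigma(\mu)$ for the quantities of Lemma \ref{ints} associated with $\phi_\mu$, and define
\begin{equation}\label{T}
T(\kappa)=D\Bigl(\frac{\nu}{1+\kappa^2}\Bigr)-\frac{\kappa^2}{1+\kappa^2}\,\Sigma\Bigl(\frac{\nu}{1+\kappa^2}\Bigr).
\end{equation}
By Theorem \ref{T3} and the uniform decay of $Q^\kappa$, the function $T$ is continuous on $[0,\infty)$.

\begin{lemma}\label{speed}
For $R\ge R_1$ and $0\le k\le KR$,
\[
\bigl|4\pi R\,c_k(R)+T(k/R)\bigr|\le C/R .
\]
\end{lemma}

\begin{proof}
Write $u_{k,R}=\Rot_{k\vartheta}v(s,z)$. On $\{s>-R\}$ we have
\[
|v-Q^\kappa|+|\nabla v-\nabla Q^\kappa|\le CR^{-1}e^{-\beta\rho}.
\]
We insert this into \eqref{P}, use $r=R+s$ and $dx=r\,d\vartheta\,ds\,dz$, and divide by $2\pi R$. By Lemma \ref{ints},
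\[
\int_{\R^2}\bigl(|Q^\kappa_z|^2+2V(Q^\kappa)\bigr)+O(R^{-1})=R\,c_k(R)\bigl(-4\pi+O(R^{-1})\bigr).
\]
With $\mu=\nu/a$, a change of variables and Lemma \ref{ints} show that the integral on the left equals
\[
D(\mu)+\frac1a\Bigl(1-\frac\nu\mu\Bigr)\Sigma(\mu)=T(\kappa).
\]
Since $R\,c_k(R)$ is bounded, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $K=1$ and fix $k\ge0$. By Lemma \ref{speed},
\[
4\pi R\,c_k(R)\to-T(0)=-D(\nu)<0\qquad\text{as }R\to\infty .
\]
Since $c_k$ is continuous, it takes every value in some interval $(-c_0,0)$. For these speeds Lemma \ref{sol} provides a nonconstant localized solution with $|\mathcal H|=k$.

The reflection $x_2\mapsto-x_2$ of the domain keeps $c$ and reverses the sign of $\mathcal H$. The reflection $x_3\mapsto-x_3$ reverses both signs. Hence all signs of $c$ and $\mathcal H$ occur.
\end{proof}

\section{Proof of Theorem \ref{T2}}

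We first show that a large twist reverses the direction of motion.

\begin{lemma}\label{sign}
For $0<\nu<1$, we have $T(\kappa)\to-\infty$ as $\kappa\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{T} and Lemma \ref{ints},
\[
T(\kappa)\le4\pi-\Bigl(\frac{\kappa^2}{1+\kappa^2}-\frac12\Bigr)\Sigma\Bigl(\frac{\nu}{1+\kappa^2}\Bigr),
\]
and $\Sigma(\mu)\to\infty$ as $\mu\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2} (Existence part)]
Let $0<\nu<1$. Since $T(0)>0$, Lemma \ref{sign} allows us to choose $0<\kappa_0<1<K$ with $T(\kappa_0)>0>T(K)$. We apply Section 3 with this $K$.

If $k\ge KR_1$, then $c_k$ is defined and continuous on $[k/K,k/\kappa_0]$. By Lemma \ref{speed}, for all large $k$,
\[
c_k(k/K)>0>c_k(k/\kappa_0).
\]
So $c_k(R)=0$ for some $R$ in this interval. For this radius the nonlocal term in \eqref{pert} vanishes, and $u_{k,R}$ solves \eqref{eq} with $c=0$. A reflection of the domain gives the other sign of the Hopf invariant.
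\end{proof}

\begin{proof}[Proof of Theorem \ref{T2} (Nonexistence part)]
Let $u$ be a localized solution with $c=0$. If $\nu\le0$, then $V\ge0$. So \eqref{P} gives $u_z=0$, and hence $u\equiv e_3$.

Let $\nu\ge1$. For $i=1,2$, the equation $\F(u)=0$ reads
\[
-\Delta u_i=(\nu-1+W)u_i,
\]
where $W=|\nabla u|^2+(1-u_3)(1+u_3-\nu)$ decays exponentially. By Kato's theorem \cite{Ka}, a Schr\"odinger operator with a bounded potential that is $o(|x|^{-1})$ has no positive eigenvalue. Thus $u_i=0$ if $\nu>1$.

If $\nu=1$, consider the Kelvin transform $\tilde u_i(x)=|x|^{-1}u_i(x/|x|^2)$. It vanishes to infinite order at the origin and solves $-\Delta\tilde u_i=|x|^{-4}W(x/|x|^2)\tilde u_i$, an equation with bounded potential. By strong unique continuation, $\tilde u_i=0$.

In both cases $u_1=u_2=0$, so $u\equiv e_3$.
\end{proof}

\section{Proof of Theorem \ref{T3}}

We use a shooting method, as in \cite{BLP,K,M}. The substitution $\phi=\pi-\rho\omega$ turns \eqref{ode} into an equation $\omega''+3\omega'/\rho=F(\rho^2,\omega,\mu)$ with $F$ smooth. So for each $b\ge0$ there is a unique solution $\phi(\cdot\,;b)=\pi-b\rho+O(\rho^3)$. It exists for all $\rho>0$, and the corresponding map \eqref{Q} is smooth in $(s,z,\mu,b)$.

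For $b>0$, let $(0,\rho_b)$ be the maximal interval on which $\phi>0$ and $\phi'<0$. Define
\[
\mathcal A=\{b:\ \rho_b<\infty,\ \phi(\rho_b)=0\},\qquad
\mathcal B=\{b:\ P<0\text{ somewhere in }(0,\rho_b)\}.
\]
Zeros of $\phi$ are simple, so both conditions are open in $(\mu,b)$.

\subsection{Existence of a profile}

\begin{lemma}\label{shoot}
The sets $\mathcal A$ and $\mathcal B$ are disjoint, and $\phi(\cdot\,;b)$ is a profile if and only if $b\notin\mathcal A\cup\mathcal B$. All small $b>0$ belong to $\mathcal A$, and all large $b$ belong to $\mathcal B$. In particular, a profile exists.
\end{lemma}

\begin{proof}
By \eqref{Pprime}, once $P$ is negative it decreases up to $\rho_b$. Since $\sin^2\phi\ge-2P$, the function $\phi$ then stays away from $0$ on $(0,\rho_b)$. So an element of $\mathcal B$ neither lies in $\mathcal A$ nor gives a profile.

If $b\notin\mathcal A\cup\mathcal B$, then $-\rho\phi'\ge\sin\phi$ on $(0,\rho_b)$. This forces $\rho_b=\infty$ and $\phi(\infty)=0$.

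As $b\to\infty$, the function $\phi(\sigma/b;b)$ converges in $C^1_{loc}[0,\infty)$ to $\pi-2\arctan(\sigma/2)$. With $h_0=(\sigma^2-4)/(\sigma^2+4)$, \eqref{Pprime} gives
\[
b^2P(\sigma/b)\to\int_0^\sigma\tau^2\bigl(\mu-h_0(\tau)\bigr)h_0'(\tau)\,d\tau .
\]
The right-hand side tends to $-\infty$ as $\sigma\to\infty$, because $\mu<1$ and $h_0'\sim16\tau^{-3}$. So large values of $b$ lie in $\mathcal B$.

To treat small $b$, put $Y(\theta)=\frac12\sin^2\theta+\mu(1+\cos\theta)$. Choose $\theta_0\in(\frac\pi2,\pi)$ so close to $\pi$ that $Y>Y(\theta_0)$ on $[0,\theta_0)$. As long as $h<\mu$ we have $P>0$, so $\phi$ decreases to $\theta_0$ at some point $\sigma_b$. By continuous dependence, $\sigma_b\to\infty$ as $b\to0$. By \eqref{Pprime}, $P(\sigma_b)\le2\sigma_b^2$, so $\phi'(\sigma_b)$ stays bounded.

Along a subsequence of any sequence $b\to0$, the translates $\phi(\sigma_b+\cdot)$ therefore converge in $C^2_{loc}$ to a solution of
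\[
\theta''=Y'(\theta),\qquad \theta(0)=\theta_0,\qquad\theta'(0)\le0 .
\]
Here $\theta''(0)<0$ and $\frac12\theta'^2\ge Y(\theta)-Y(\theta_0)$. Thus $\theta$ decreases with nonzero derivative until it crosses $0$. Hence small values of $b$ lie in $\mathcal A$.

The last assertion follows from the connectedness of $(0,\infty)$.
\end{proof}

\subsection{Radial perturbations and uniqueness}

For a profile $\phi=\phi(\cdot\,;b)$, the linearization of \eqref{ode} is
\[
L_1=-\partial_\rho^2-\frac1\rho\partial_\rho+\Bigl(1+\frac1{\rho^2}\Bigr)\cos2\phi-\mu\cos\phi .
\]
The function $\psi=-\partial_b\phi$ solves $L_1\psi=0$ and satisfies $\psi\sim\rho$ near $0$. Every solution that is bounded near $0$ is a multiple of $\psi$. From \eqref{ode} we compute
\begin{equation}\label{range}
L_1(\sin\phi)=g\sin\phi,\qquad L_1(\rho\phi')=-2(h-\mu)\sin\phi .
\end{equation}

\begin{lemma}\label{rad}
We have $\psi<0$ and $\psi'<0$ for large $\rho$, and $\psi\to-\infty$ as $\rho\to\infty$.
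\end{lemma}

\begin{proof}
For any linear combination $\Psi$ of $\sin\phi$ and $\rho\phi'$,
\begin{equation}\label{wr}
\rho(\Psi\psi'-\psi\Psi')=\int_0^\rho\psi\,(L_1\Psi)\,\sigma\,d\sigma .
\end{equation}
Suppose that $\psi>0$ everywhere, and take $\Psi=\sin\phi$. Since $g<0$, there is $\delta>0$ such that $(\psi/\sin\phi)'\le-\delta/(\rho\sin^2\phi)$ for $\rho\ge1$. This makes $\psi$ negative for large $\rho$, a contradiction. So $\psi$ has a first zero $\rho_0$.

Since $g(\rho_0)\ne0$, we can choose $\alpha\in\R$ such that $\alpha g-2(h-\mu)$ vanishes at $\rho_0$. By Lemma \ref{shape}, this function of $h$ is convex or concave. It is positive at $h=-1$ and negative at $h=1$. Hence it is positive for $\rho<\rho_0$ and negative for $\rho>\rho_0$. Take
\[
\Psi=\alpha\sin\phi+\rho\phi'=(\alpha-y)\sin\phi .
\]
By \eqref{range}, the right-hand side of \eqref{wr} is positive and increasing up to the second zero of $\psi$, if there is one.

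At $\rho_0$ we have $\psi'<0$, so \eqref{wr} gives $\Psi(\rho_0)<0$. Since $y$ increases, $\Psi<0$ on $[\rho_0,\infty)$. At a second zero of $\psi$ we would have $\psi'>0$, and the left-hand side of \eqref{wr} would be negative. Therefore $\psi<0$ on $(\rho_0,\infty)$, and both sides of \eqref{wr} stay above a positive constant there.

Because $\Psi$ and $\Psi'$ decay exponentially, it follows that $|\psi|+|\psi'|\to\infty$. So the negative function $\psi$ cannot be eventually nondecreasing, and there are arbitrarily large points at which $\psi'<0$. The potential of $L_1$ is positive for large $\rho$. Beyond such a point $\rho\psi'$ is therefore negative and decreasing, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3} (Uniqueness part)]
Let $\phi=\phi(\cdot\,;b)$ be a profile. Choose $\epsilon>0$ so that the right-hand side of \eqref{ode} has positive derivative with respect to $\phi$ on $[0,\epsilon]$. Fix $\rho_2$ with $\phi(\rho_2)<\epsilon$, $\psi(\rho_2)<0$ and $\psi'(\rho_2)<0$.

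Let $\tilde b\ne b$ be close to $b$, and put $d=\phi(\cdot\,;\tilde b)-\phi$. Then $\rho_{\tilde b}>\rho_2$, and both $d(\rho_2)$ and $d'(\rho_2)$ have the sign of $\tilde b-b$. On $[\rho_2,\rho_{\tilde b})$ the function $(\rho d')'$ has the sign of $d$, so $d$ and $d'$ keep their sign there.

If $\tilde b<b$, it follows that $\phi(\cdot\,;\tilde b)$ reaches $0$ with negative derivative, so $\tilde b\in\mathcal A$. If $\tilde b>b$, then $\phi(\cdot\,;\tilde b)\ge d(\rho_2)>0$ on $(0,\rho_{\tilde b})$, so $\tilde b\in\mathcal B$ by Lemma \ref{shoot}.

Thus the complement of $\mathcal A\cup\mathcal B$ is compact and discrete. The open interval between two consecutive points of it would be covered by the disjoint open sets $\mathcal A$ and $\mathcal B$, and would meet both. This is impossible, so the complement is a single point $b(\mu)$.

For small $\delta>0$ we have $b(\mu)-\delta\in\mathcal A$ and $b(\mu)+\delta\in\mathcal B$, and these conditions persist when $\mu$ varies slightly. Hence $b(\mu)$ is continuous, and so is $Q_\mu$.
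\end{proof}

\subsection{Nonradial perturbations}

\begin{proof}[Proof of Theorem \ref{T3} (Nondegeneracy part)]
For $\rho>0$, write $w=p_1n_1+p_2n_2$ in the orthonormal frame
\[
n_1=(\cos\phi\cos\chi,\cos\phi\sin\chi,-\sin\phi),\qquad n_2=(-\sin\chi,\cos\chi,0).
\]
With $L_2=L_1-g$, the equation $\mathcal Jw=0$ becomes
\[
L_1p_1-\frac{\partial_\chi^2p_1}{\rho^2}+\frac{2h}{\rho^2}\partial_\chi p_2=0,\qquad
L_2p_2-\frac{\partial_\chi^2p_2}{\rho^2}-\frac{2h}{\rho^2}\partial_\chi p_1=0 .
\]
We expand in Fourier series in $\chi$. All coefficients are bounded functions of $\rho$.

The mean of $p_1$ is a bounded multiple of $\psi$, so it vanishes by Lemma \ref{rad}. By \eqref{range} we have $L_2\sin\phi=0$, and any independent solution is unbounded at $0$. So the mean of $p_2$ is a multiple of $\sin\phi$. This corresponds to the field $e_3\times Q$.

For $j\ge1$, the modes have the form
\[
(p_1,p_2)=(f_1\cos j\chi,\ f_2\sin j\chi)\qquad\text{or}\qquad(p_1,p_2)=(f_1\sin j\chi,\ -f_2\cos j\chi).
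\]
In both cases $f_\pm=f_1\pm f_2$ solve
\begin{equation}\label{mode}
\Bigl(\frac{L_1+L_2}2+\frac{j^2\pm2jh}{\rho^2}\Bigr)f_\pm+\frac g2f_\mp=0 .
\end{equation}
The fields $-Q_s$ and $-Q_z$ are of these two forms with $j=1$. Both give the solution
\[
F_\pm=(y\pm1)\frac{\sin\phi}{\rho},
\]
which is positive by Lemma \ref{shape}.

Let $\zeta\in C_c^\infty(0,\infty)$ and put $\alpha_\pm=\zeta f_\pm/F_\pm$. We multiply \eqref{mode} by $\zeta^2f_\pm$, subtract the equation for $F_\pm$ multiplied by $\alpha_\pm^2F_\pm$, sum over both signs and integrate against $\rho\,d\rho$. The result is
\begin{multline*}
\int_0^\infty\Bigl[\sum_\pm F_\pm^2(\alpha_\pm')^2-\frac g2F_+F_-(\alpha_+-\alpha_-)^2
+\sum_\pm\frac{(j-1)(j+1\pm2h)}{\rho^2}\,\zeta^2f_\pm^2\Bigr]\rho\,d\rho\\
=\int_0^\infty(\zeta')^2(f_+^2+f_-^2)\,\rho\,d\rho .
\end{multline*}
Since $g<0$, every term on the left is nonnegative. Take $\zeta(\rho)=\zeta_0(n^{-1}\log\rho)$, where $\zeta_0\in C_c^\infty(\R)$ equals $1$ near $0$. The right-hand side is then $O(1/n)$, because $f_\pm$ are bounded.

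Letting $n\to\infty$, we find that $f_\pm=0$ for $j\ge2$, and that $(f_+,f_-)$ is a constant multiple of $(F_+,F_-)$ for $j=1$. Hence $w$ is a linear combination of $Q_s$, $Q_z$ and $e_3\times Q$.
\end{proof}

\end{document}
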